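\documentclass[11pt]{amsart}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{cor}{Corollary}
\newtheorem{prop}[cor]{Proposition}
\newtheorem{thm}[cor]{Theorem}
\numberwithin{cor}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title[A Finite-Volume Criterion for Isotropic Random Walks]{A Finite-Volume Criterion for Homogenization and for the Existence of an Invariant Measure for Isotropic Random Walks in Random Environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

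\begin{document}

\begin{abstract}
We consider uniformly elliptic random walks on $\Z^d$, $d\geq3$, in isotropic random environments generated locally by independent variables, with no restriction on the strength of the disorder. We prove that five properties are equivalent: a box-crossing estimate, a polynomial bound on the probability of hitting points, homogenization of the Dirichlet problem, the existence of an invariant density with enough moments, and a uniform quenched invariance principle. They are also equivalent to a condition on finitely many finite boxes, so the laws for which they hold form an open set. This extends the theorem of Bricmont and Kupiainen from perturbations of simple random walk to perturbations of any environment with these properties.
\end{abstract}

\maketitle

\section{Introduction}

Bricmont and Kupiainen \cite{BK} proved a quenched invariance principle in dimensions $d\geq3$ for isotropic random environments which are small perturbations of simple random walk. Sznitman and Zeitouni \cite{SZ} proved the corresponding theorem for diffusions, and Fehrman \cite{F1} used their estimates to construct an invariant measure for the environment seen from the particle. All three works depend on a small parameter. This paper replaces smallness by conditions which make sense at any strength of disorder, and which are necessary as well as sufficient.

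We work on the lattice, and $\abs{\cdot}$ is the supremum norm. Fix $\kappa>0$ and an integer $\ell\geq0$. An environment $\omega$ assigns to each $x\in\Z^d$ a probability vector $\omega_x$ on the $2d$ unit vectors, with
\begin{equation}\label{elliptic}\omega_x(e)\geq\kappa\quad\textrm{for all }x\textrm{ and }e.\end{equation}
We assume that, for independent and identically distributed variables $(\eta_x)_{x\in\Z^d}$ and a measurable map $\Phi$,
\begin{equation}\label{factor}\omega_x=\Phi\big((\eta_{x+z})_{\abs{z}\leq\ell}\big).\end{equation}
We also assume that, for every orthogonal map $O$ preserving $\Z^d$,
\begin{equation}\label{isotropy}\big(\omega_{Ox}(Oe)\big)_{x,e}\;\;\textrm{and}\;\;\big(\omega_x(e)\big)_{x,e}\;\;\textrm{have the same law.}\end{equation}
Let $\fM(\kappa,\ell)$ be the set of laws $\PP$ of such environments, with the topology of weak convergence. The case $\ell=0$ is the i.i.d.\ model.

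Under $P_{x,\omega}$ the walk $X$ starts at $x$ and jumps from $y$ to $y+e$ with probability $\omega_y(e)$. We write $T_U$ for the exit time from $U$, $H_A$ for the hitting time of $A$, $G$ for the Green function, and $B_r(x)=\{y\in\Z^d:\abs{y-x}<r\}$, with $B_r=B_r(0)$. With $(\theta_x\omega)_y=\omega_{x+y}$, a measure is \emph{invariant} if it is invariant for the Markov chain $\theta_{X_n}\omega$.

Three definitions enter the main result. None of them involves time. First, for integers $K\geq2$, $r\geq1$ and for $c>0$, the \emph{box-crossing event} $\cB_{K,c}(r)$ is the set of environments such that
\begin{align}
P_{x,\omega}\big(H_{B_r(y)}<T_{B_{Kr}}\big)&\geq c&&\textrm{for all }x,y\in B_{2r},\label{cross1}\\
P_{x,\omega}\big(H_{B_{r+1}}<T_{B_{K^2r}}\big)&\leq 1/5&&\textrm{for all }\abs{x}=Kr.\label{cross2}
\end{align}
Second, points are \emph{$(\alpha,M)$-polar at scale $r$} if
\begin{equation}\label{polar}\PP\Big(\max_{\abs{x}=r}P_{x,\omega}\big(H_0<T_{B_{2r}}\big)>r^{-\alpha}\Big)\leq r^{-M}.\end{equation}
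Third, the \emph{homogenization error} in $B_R$ is
\begin{equation}\label{error}\cE(R)=\cE(R,\omega)=\max_p\max_{x\in B_R}\big|E_{x,\omega}\,p(X_{T_{B_R}}/R)-p(x/R)\big|,\end{equation}
where $p$ ranges over the harmonic polynomials $z_i$, $z_iz_j$ and $z_i^2-z_j^2$, for $i\neq j$.

\begin{thm}\label{main}
Let $d\geq3$. There are constants $p_0=p_0(d)$ and $M_0(\alpha)=M_0(\alpha,d)$ such that, for every $\PP\in\fM(\kappa,\ell)$, the following are equivalent.
\begin{enumerate}
\item[(a)] For some $K$ and $c$, $\PP(\cB_{K,c}(r))\to1$ as $r\to\infty$.
\item[(b)] For some $\alpha\in(0,1]$, points are $(\alpha,M_0(\alpha))$-polar at all large scales.
\item[(c)] $\cE(R)\to0$ in probability as $R\to\infty$.
\item[(d)] There is an invariant probability measure $\pi=\rho\,\PP$ with $\EE(\rho^{p_0}+\rho^{-p_0})<\infty$.
\item[(e)] There is $\overline\sigma>0$ such that, for almost every $\omega$ and every sequence $\abs{x_n}\leq n$, the law of $(X_{[nt]}-x_n)/\sqrt n$ under $P_{x_n,\omega}$ converges to that of a Brownian motion with covariance $\overline\sigma^2I$.
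\end{enumerate}
When these hold, $\pi$ is ergodic and is the only invariant probability measure absolutely continuous with respect to $\PP$. There is a random variable $\cK$ with finite moments of all orders such that, for all $x$,
$$\cK^{-1}\leq\rho\leq\cK\quad\textrm{and}\quad\cK^{-1}(1+\abs{x})^{2-d}\leq G(x,0)\leq\cK(1+\abs{x})^{2-d}.$$
Moreover, for some $\gamma_0=\gamma_0(d)>0$ and $C>0$, the probabilities $\PP(\cE(R)>R^{-\gamma_0})$ and $\PP(E_{0,\omega}T_{B_R}>CR^2)$ decay faster than any power of $R$.
\end{thm}

We call a law \emph{diffusive} if it satisfies these conditions. Conditions (a) and (b) make no comparison with Brownian motion: the constants $c$ and $\alpha$ may be arbitrarily small and $K$ arbitrarily large. They nevertheless force a deterministic Brownian limit, the exponent $d-2$, and the time scale $R^2$. The second theorem shows that diffusivity can be verified in finite volume.

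\begin{thm}\label{criterion}
Let $d\geq3$. There exist $\epsilon_0,\vartheta_0\in(0,1)$ depending only on $d$, and $L_0=L_0(d,\kappa,\ell)$, such that $\PP\in\fM(\kappa,\ell)$ is diffusive if and only if, for some $L\geq L_0$,
\begin{equation}\label{window}\PP(\cE(R)>\epsilon_0)\leq\epsilon_0\quad\textrm{for every integer }R\in[L^{\vartheta_0},L].\end{equation}
The diffusive laws form an open subset of $\fM(\kappa,\ell)$.
\end{thm}

\begin{cor}\label{stable}
Let $d\geq3$. Suppose that $\PP\in\fM(\kappa,\ell)$ is diffusive; this is the case for every doubly stochastic environment, and for every random conductance model with conductances bounded away from zero and infinity. Then there is $\delta>0$ such that every $\PP'\in\fM(\kappa,\ell)$ which can be coupled with $\PP$ so that $\sup_x\EE\abs{\omega_x-\omega'_x}\leq\delta$ is diffusive.
\end{cor}

The perturbation need not preserve reversibility or any other structure except isotropy, and it may be large on a sparse set. Taking for $\PP$ the simple random walk gives an independent proof of the invariance principle of \cite{BK} and the lattice version of \cite[Theorem 1.1]{F1}.

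We do not prove that every law in $\fM(\kappa,\ell)$ is diffusive. Since $\fM(\kappa,0)$ is connected, Theorem \ref{criterion} reduces this question, in the i.i.d.\ case, to showing that the diffusive laws form a closed set. We also note that (\ref{factor}) is more restrictive than the finite range dependence assumed in \cite{SZ,F1}.

The proof consists of two implications, each valid on a finite range of scales. The first derives homogenization from (\ref{polar}). In Proposition \ref{local}, the effect of one site on a harmonic function is bounded by the probability of hitting that site, multiplied by the square root of the quadratic variation that the associated martingale accumulates near it. The total quadratic variation is at most one. So, if points are polar, the value of a harmonic function at $y$ is nearly determined by the environment close to $y$. In Proposition \ref{concentration} we remove this remaining dependence. Isotropy allows the walk, at a polynomial cost, to turn in a prescribed direction and cross unexplored territory, after which the environment around it has a fixed law.

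The second implication, Proposition \ref{topolar}, derives (\ref{polar}), with $M$ as large as we like, from box-crossing estimates whose failure probability is only a small constant. The first implication gains a power of the scale and the second loses only a constant factor, so they can be iterated. Traps and time play no role until this iteration is complete.

The closest earlier work is perturbative. Exit laws were studied by Bolthausen and Zeitouni \cite{BZ} and by Baur and Bolthausen \cite{BB}. The passage from exit laws to exit times is left open on the lattice in \cite{Ba1,Ba2}, see also \cite{F2}; the last estimate in Theorem \ref{main} implies the bound assumed as hypothesis A2 in \cite{Ba1}. Non-perturbative invariance principles without ballisticity are known under special structure, as for balanced \cite{La}, reversible \cite{Ko}, doubly stochastic \cite{KT} and partially deterministic \cite{BSZ} environments, and Sabot \cite{Sa} constructed invariant measures for Dirichlet environments. Theorems \ref{main} and \ref{criterion} are counterparts, in the diffusive regime, of the effective and polynomial criteria for ballisticity of Sznitman \cite{Sz} and of Berger, Drewitz and Ram\'irez \cite{BDR}. The ballisticity conjecture itself is the subject of the recent preprint \cite{OA}, which we do not use.

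Several devices are borrowed. Sensitivity estimates are a standard tool in homogenization, see Gloria and Otto \cite{GO}. The randomized exit domains come from \cite{BZ}, the blind steps from Comets and Zeitouni \cite{CZ}, the cutting of a path at its minimum from Hammersley and Welsh \cite{HW}, and the rerouting around bad clusters from Antal and Pisztora \cite{AP}. A comparison with birth and death chains is used in \cite{Sz}, and a condition like (\ref{cross1}) appears in Berestycki, Laslier and Ray \cite{BLR}.

Section 2 contains the notation and some deterministic estimates. We prove the first implication in Section 3, and the second, together with the finite-volume criterion, in Section 4. Section 5 treats the Green function and the invariant measure. In Section 6 we prove the invariance principle and complete the proofs of the theorems.

\section{Preliminaries}

\subsection{Notation}

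The Euclidean norm is $\abs{\cdot}_2$, the integer part is $[\cdot]$, and $\norm{\cdot}_q$ is the norm in $L^q(\PP)$. We usually write $P_x$ and $E_x$ for $P_{x,\omega}$ and $E_{x,\omega}$, and we write $\mathbf{P}_x$ and $\mathbf{E}_x$ for the annealed law and expectation. The first return time to $x$ is $H_x^+$, and $G_U$ is the Green function of the walk killed on leaving $U$. Scales are integers. In Sections 2 to 4, the constants $C$ and $c$, and the meaning of ``large'', depend only on $d,\kappa,\ell$ and the parameters in the statement. In Sections 5 and 6 they may also depend on $\PP$.

\subsection{The Random Environment}

The standing hypothesis is
\begin{equation}\label{steady}d\geq3\quad\textrm{and}\quad\PP\in\fM(\kappa,\ell).\end{equation}
We regard functions of $\omega$ as functions of $\eta$, and use the following consequence of \cite[Theorem 2]{BBLM}. Let $Z$ be a function of finitely many independent variables, and let $V$ be a random variable which bounds the sum, over these variables, of the square of the largest change in $Z$ caused by altering that variable alone. Then, for $q\geq2$ and a universal constant $C$,
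\begin{equation}\label{bblm}\norm{Z-\EE Z}_q\leq C\sqrt q\,\norm{V}_{q/2}^{1/2}.\end{equation}

\begin{prop}\label{compare}
Let $U$ be finite, let $\lambda\in(0,1]$, and let $g(x,y)=E_x\sum_{n<T_U}\lambda^n\mathbf{1}_{\{X_n=y\}}$. If two environments satisfying (\ref{elliptic}) differ at $k$ sites, the corresponding functions satisfy $g'\leq\kappa^{-2k}g$.
\end{prop}

\begin{proof}
It suffices to change one site $z\in U$. Let $g_z$ be defined like $g$, with $U\setminus\{z\}$ in place of $U$, and let $a(x)=E_x(\lambda^{H_z};H_z<T_U)$. Neither depends on $\omega_z$. We have $g(x,y)=g_z(x,y)+a(x)g(z,y)$ and
$$g(z,y)=\frac{\mathbf{1}_{\{y=z\}}+\lambda\sum_e\omega_z(e)g_z(z+e,y)}{1-\lambda+\lambda\sum_e\omega_z(e)(1-a(z+e))}.$$
The numerator and denominator are affine in $\omega_z$ with nonnegative coefficients, so each changes by a factor in $[\kappa,\kappa^{-1}]$.
\end{proof}

\subsection{Coarse-Grained Steps}

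A \emph{step of size $s$} from $x$ is a stopping time $\tau$, possibly using independent randomness, such that $Y=X_\tau-x$ satisfies $\abs{Y}\geq s$, and $\abs{X_n-x}\leq2s$ for $n\leq\tau$. It has \emph{accuracy} $\beta$ if, for some $v\in[s^2/d,4s^2]$,
\begin{equation}\label{accuracy}\abs{E_xY}\leq\beta s\quad\textrm{and}\quad\abs{E_xYY^t-vI}\leq\beta s^2.\end{equation}
In that case Taylor's formula gives, for smooth $\psi$,
\begin{equation}\label{taylor}\Big|E_x\psi(x+Y)-\psi(x)-\frac v2\Delta\psi(x)\Big|\leq C\Big(\beta s\abs{D\psi(x)}+\beta s^2\abs{D^2\psi(x)}+s^3\sup_{\abs{z-x}\leq2s}\abs{D^3\psi(z)}\Big).\end{equation}
The constants in this subsection do not depend on $\kappa$ or $\ell$.

\begin{prop}\label{harmonic}
There is $c>0$ with the following property. Let $s\leq R$ and $D\subset B_R$, and suppose that from every point of $D$ there is a step of size $s$ and accuracy $\beta\leq cs/R$. Let $\psi$ be harmonic within distance $3s/R$ of $D/R$, with derivatives up to order three bounded there by $A$. Then, for $x\in D$,
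$$\abs{E_x\psi(X_{T_D}/R)-\psi(x/R)}\leq CA(\beta R/s+s/R).$$
\end{prop}

\begin{proof}
Concatenate steps, and let the $N$th be the first during which the walk leaves $D$. The first $N$ steps start in $D$. Each increases the expectation of $\abs{X}_2^2$ by at least $s^2-C\beta sR\geq s^2/2$, so
\begin{equation}\label{number}E_xN\leq CR^2/s^2.\end{equation}
By (\ref{taylor}), each changes the expectation of $\psi(X/R)$ by at most $CA(\beta s/R+s^3/R^3)$. Finally, $X_{T_D}$ and the endpoint of the $N$th step are both within $2s$ of the starting point of that step.
\end{proof}

\begin{prop}\label{tocross}
For each $a\in(0,1)$ there exist $\epsilon,c>0$ such that, if $R\geq1/\epsilon$ and $\cE(R)\leq\epsilon$, then
\begin{equation}\label{steer}P_x\big(H_{B_{aR}(y)}<T_{B_{R/2}}\big)\geq c\quad\textrm{for all }x,y\in B_{R/8d}.\end{equation}
Furthermore, for $K_1=8d$, there exist $\epsilon_1,c_1>0$ such that $\cB_{K_1,c_1}(r)$ holds whenever $r\geq1/\epsilon_1$ and both $\cE(2K_1r)$ and $\cE(2K_1^2r)$ are at most $\epsilon_1$.
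\end{prop}

\begin{proof}
Let $s=[\epsilon^{1/4}R]$, and from $x\in B_{R/2}$ take as a step the exit time from $B_s(x)$. For each $p$ in (\ref{error}), the function $x\mapsto E_xp(X_{T_{B_R}}/R)$ is harmonic for the walk in $B_R$ and is within $\epsilon$ of $p(\cdot/R)$. Optional stopping gives $\abs{E_xp((x+Y)/R)-p(x/R)}\leq2\epsilon$. Hence (\ref{accuracy}) holds with $v=E_x\abs{Y}_2^2/d$ and $\beta=C\epsilon^{1/2}$. For small $\epsilon$, Proposition \ref{harmonic} therefore applies to subsets of $B_{R/2}$, with an error $CA\epsilon^{1/4}$.

For (\ref{steer}) we may assume $\abs{x-y}\geq aR$. Take $\psi(z)=\abs{z-y/R}_2^{2-d}$ and $D=\{aR/2<\abs{z-y}_2<R/3\}$. Then $\psi(\cdot/R)$ is at least $6^{d-2}$ at $x$, at most $3^{d-2}$ on the outer boundary, and at most $(4/a)^{d-2}$ on the inner boundary. This proves (\ref{steer}), and (\ref{cross1}) is the case $R=2K_1r$, $a=1/16d$.

For (\ref{cross2}) take $R=2K_1^2r$, $\psi(z)=\abs{z}_2^{2-d}$ and $D=\{r<\abs{z}<K_1^2r\}$. The probability in question is at most $(\sqrt d/K_1)^{d-2}+C\epsilon^{1/4}\leq1/5$.
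\end{proof}

\section{The Concentration of the Exit Law}

In this section we derive homogenization from (\ref{polar}). Fix $\alpha\in(0,1]$ and, for large $L$, set
\begin{equation}\label{exponents}\gamma=\frac{\alpha}{192d}\quad\textrm{and}\quad r=[L^{1/12d}].\end{equation}
Let $U=\Z^d\cap\prod_i(-a_i,b_i)$, where the $a_i$ and $b_i$ are independent and uniform on $\{L+1,\dots,2L\}$. Thus $B_L\subset U\subset B_{2L}$. The \emph{$L$-step} from $x$ is the exit time from $x+U$, for an independent copy of $U$.

Fix $\lambda\in(0,1]$ and $F:\Z^d\to[-1,1]$ with $\abs{F(x)-F(y)}\leq\abs{x-y}/L$. Define
$$h_U(x)=E_x\big(\lambda^{T_U}F(X_{T_U})\big),$$
and let $h$ be the average of $h_U$ over $U$. Write $\eta^y=(\eta_{y+z})_{z\in B_r}$, and let $\Psi_y(\eta^y)$ be obtained from $h(y)$ by integrating out all the other variables. The laws of $U-y$ and $U$ differ by at most $2d\abs{y}/L$ in total variation. By stationarity,
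\begin{equation}\label{shift}\sup\abs{\Psi_y-\Psi_0}\leq C\abs{y}/L.\end{equation}

The first proposition shows that $h(y)$ is nearly a function of $\eta^y$.

\begin{prop}\label{local}
Assume (\ref{steady}). For every $q\geq2$ there is $M=M(\alpha,q,d)$ such that, if points are $(\alpha,M)$-polar at all scales in $[L^{2\gamma/d},4L]$, then
$$\norm{h(y)-\Psi_y(\eta^y)}_q\leq CL^{-4\gamma}\quad\textrm{for all }y\in B_L.$$
\end{prop}

\begin{proof}
By Minkowski's inequality we may fix $U$. Let $s_0$ be the largest power of two not exceeding $r^{\alpha/2d}$, so that $s_0\geq L^{2\gamma/d}$. Let $\mathcal G$ be the event that $P_x(H_z<T_{B_{2s}(z)})\leq s^{-\alpha}$ whenever $z\in B_{2L}$, $s\in[s_0,4L]$ is a power of two, and $\abs{x-z}=s$. Then
\begin{equation}\label{goodprob}\PP(\mathcal G^c)\leq CL^ds_0^{-M}.\end{equation}
Divide the path, after it first reaches distance $s$ from $z$, at its successive exits from $B_{2s}(z),B_{4s}(z),\dots$. We find that on $\mathcal G$, for the same $z$ and $s$,
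\begin{equation}\label{farhit}P_x(H_z<T_U)\leq\sum_{j\geq0}(2^js)^{-\alpha}\leq Cs^{-\alpha}\quad\textrm{whenever }\abs{x-z}\geq s.\end{equation}

Fix an environment in $\mathcal G$. Consider the walk which is stopped on leaving $U$ and, at each earlier step, is sent with probability $1-\lambda$ to a cemetery where $h_U=0$. The values $N_n$ of $h_U$ along this walk form a martingale bounded by one. Its Green function is the function $g$ of Proposition \ref{compare}, and $g(y,z)=a(y,z)g(z,z)$, where $a(y,z)$ is the probability of visiting $z$ from $y$.

Let $\omega'$ be obtained by altering $\eta_w$. It agrees with $\omega$ outside $B_{\ell+1}(w)$. Subtracting the equations for $h_U'$ and $h_U$ gives
$$h_U'(y)-h_U(y)=\sum_{z\in U\cap B_{\ell+1}(w)}g'(y,z)\sum_e\big(\omega'_z(e)-\omega_z(e)\big)\big(\lambda h_U(z+e)-h_U(z)\big).$$
By (\ref{elliptic}) and Proposition \ref{compare},
\begin{equation}\label{influence}\abs{h_U'(y)-h_U(y)}\leq C\sum_{z\in U\cap B_{\ell+1}(w)}a(y,z)\,g(z,z)\,E_z\abs{N_1-N_0}.\end{equation}

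The factor $g(z,z)$ may be large, but it is compensated by the last factor. For the walk started at $z$, let $\sigma$ be the first time it is killed or leaves $U\cap B_{s_0}(z)$, and set $W(z)=E_z(N_\sigma-N_0)^2$. Optional stopping at $\sigma\wedge H_z^+$, followed by renewal at $z$, gives
$$E_z\abs{N_1-N_0}\leq E_z\big(\abs{N_\sigma-N_0};\sigma<H_z^+\big)=P_z(\sigma<H_z^+)\,E_z\abs{N_\sigma-N_0}.$$
By (\ref{farhit}), the walk returns to $z$ after time $\sigma$ with probability at most $1/2$. Therefore $g(z,z)^{-1}\geq\frac12P_z(\sigma<H_z^+)$, and
\begin{equation}\label{cancel}g(z,z)E_z\abs{N_1-N_0}\leq2W(z)^{1/2}.\end{equation}

For the walk started at $y$, let $\sigma_z$ be the analogous exit time following $H_z$. If $H_z\leq n<\sigma_z$, then $z\in B_{s_0}(X_n)$. Hence, by orthogonality of martingale increments,
\begin{equation}\label{quadratic}\sum_{z\in U}a(y,z)W(z)=E_y\sum_{z\in U}\;\sum_{H_z\leq n<\sigma_z}(N_{n+1}-N_n)^2\leq(2s_0)^d.\end{equation}

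If $w\notin B_r(y)$, the sites in (\ref{influence}) satisfy $\abs{z-y}\geq r/2$, so that $a(y,z)\leq Cr^{-\alpha}$ by (\ref{farhit}). By (\ref{influence}), (\ref{cancel}) and (\ref{quadratic}), the sum over $w\notin B_r(y)$ of the squared changes in $h_U(y)$ is at most
$$C\sum_{\abs{z-y}\geq r/2}a(y,z)^2W(z)\leq Cr^{-\alpha}s_0^d\leq Cr^{-\alpha/2}\leq CL^{-8\gamma}.$$
Outside $\mathcal G$ this sum is at most $CL^d$. By (\ref{goodprob}), its $L^{q/2}$ norm is at most $CL^{-8\gamma}$ if $M$ is large in terms of $\alpha$, $q$ and $d$. We conclude by applying (\ref{bblm}) conditionally on $\eta^y$.
\end{proof}

To show that $\Psi_0$ is nearly constant, we reveal the environment along the path. At each time, toss an independent coin whose outcome is the unit vector $e$ with probability $\kappa$, for each $e$. In that case the walk makes the \emph{blind step} $e$. With the remaining probability $1-2d\kappa$, the walk at $x$ moves according to $(\omega_x(e)-\kappa)/(1-2d\kappa)$, and the variables $\eta_w$ with $\abs{w-x}\leq\ell$ are \emph{revealed}. The variables $\eta^0$ are revealed at time zero.

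Let $\cF_n$ be generated by the coins, the path and the revealed variables up to time $n$. The probability of a given history depends only on the variables it reveals. Consequently, under $\mathbf P_0$ and given $\cF_\tau$ for a stopping time $\tau$, the unrevealed variables are independent and have their original law. A set is \emph{fresh} at a given time if no variable within distance $\ell$ of it has been revealed.

Define the half-box $V_e(s)=\{z\in B_s:z\cdot e\geq0\}$. An \emph{$(e,s)$-bridge} is a path which, after translation of its starting point to the origin, stays in $V_e(2s)$ and ends at its first visit to $\{z\cdot e=s\}$. Let $b_s$ be the annealed probability that the walk begins with an $(e,s)$-bridge. By (\ref{isotropy}) it does not depend on $e$.

\begin{prop}\label{bridge}
Assume (\ref{steady}). Then $b_s\geq(2d)^{-1}(2s)^{-d}$.
\end{prop}

\begin{proof}
With annealed probability $1/2d$ the walk leaves $B_s$ through the face $\{z\cdot e=s\}$. On this event, let $y$ minimize $y\cdot e$ over the path up to the exit time. From time $H_y$ the walk performs an $(e,s)$-bridge. A union bound over $y\in B_s$, the quenched Markov property and stationarity give $1/2d\leq\abs{B_s}b_s$.
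\end{proof}

The next proposition allows the walk to turn by a right angle at a polynomial cost.

\begin{prop}\label{turn}
Assume (\ref{steady}). Let $e\perp e'$ and $s\geq2\ell+2$. Suppose that at a stopping time the walk is at $x$ and $x+V_e(6s)$ is fresh. With conditional probability at least $cs^{-2d}$, the walk reaches, without leaving $x+V_e(6s)$, a point $x'$ at a time when $x'+V_{e'}(s)$ is fresh and contained in $x+V_e(6s)$.
\end{prop}

\begin{proof}
Translate so that $x=0$. For a bridge $\Gamma$, let $w(\Gamma)$ and $m(\Gamma)$ be its final and its maximal displacement in the direction $e'$. Let $A$ be the event that the walk performs an $(e,s)$-bridge $\Gamma$ and then reaches $\{z\cdot e'=m(\Gamma)+1\}$ before leaving $\{z\in B_{4s+2}:z\cdot e\geq s\}$.

The event $A$ occurs if the walk performs a bridge $\Gamma$, one blind step $e'$, $2\ell$ blind steps $e$, and a second $(e,s)$-bridge $\Gamma'$, with
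$$w(\Gamma)\geq0,\quad w(\Gamma')\geq0\quad\textrm{and}\quad m(\Gamma')\geq m(\Gamma).$$
The half-box used by $\Gamma'$ is fresh when $\Gamma'$ starts, so the two bridges are independent and have the same law. By reflection in the direction $e'$ and exchangeability, $A$ has conditional probability at least $\frac18\kappa^{2\ell+1}b_s^2$.

At the moment when $A$ is realized, the variables revealed since the stopping time have $e'$-coordinate at most $m(\Gamma)+\ell$. Let the walk now make $2\ell$ blind steps $e'$, arriving at $x'$. Since $x'\cdot e\geq s$ and $\abs{x'}\leq5s$, the set $x'+V_{e'}(s)$ is contained in $V_e(6s)$. It is therefore at distance more than $\ell$ from the variables revealed before the stopping time. The same is true of those revealed afterwards, since $x'\cdot e'=m(\Gamma)+2\ell+1$.
\end{proof}

\begin{prop}\label{concentration}
Assume (\ref{steady}). For every $q\geq d/\gamma$, under the hypothesis of Proposition \ref{local},
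$$\norm{h(0)-\EE h(0)}_q\leq CL^{-2\gamma}+C(1-\lambda)\norm{E_0T_{B_{\sqrt L}}}_q.$$
\end{prop}

\begin{proof}
Let $\nu$ be the annealed law of $\eta^y$ at the endpoint $y$ of the bridge, conditionally on the walk beginning with an $(e_1,r)$-bridge. The bridge and the set $B_r(y)$ both lie in $V_{e_1}(3r)$. Hence, if $X_\tau+V_{e_1}(3r)$ is fresh at a stopping time $\tau$, then given $\cF_\tau$ the walk next performs an $(e_1,r)$-bridge with probability $b_r$, and conditionally on this the variables around the endpoint have law $\nu$.

Let $w=200r$ and $R=[\sqrt L]$. For $1\leq k\leq R/w-1$, let $\tau_k$ be the first time $n$ with $T_{B_{kw}}\leq n<T_{B_{(k+1)w}}$ at which $X_n+V_{e_1}(3r)$ is fresh and contained in $B_{(k+1)w}$. Say that the $k$th attempt succeeds if $\tau_k$ exists and is followed by an $(e_1,r)$-bridge. This is decided by time $T_{B_{(k+1)w}}$.

Suppose that the walk leaves $B_{kw}$ through the face with outer normal $e$. After $2\ell$ blind steps $e$, the set $X+V_e(108r)$ is fresh. At most two applications of Proposition \ref{turn}, with $s=18r$ and $s=3r$, change the direction to $e_1$. Thus, whatever the past at time $T_{B_{kw}}$, the $k$th attempt succeeds with probability at least $cr^{-5d}$. By (\ref{exponents}), the conditional probability given $\eta^0$ that all attempts fail is at most
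\begin{equation}\label{fail}\exp(-cRr^{-5d-1})\leq\exp(-cL^{1/18}).\end{equation}

Let $\sigma$ be the end of the first successful attempt, or $T_{B_R}$ if there is none. Conditionally on $\eta^0$ and on the success of some attempt, $\eta^{X_\sigma}$ has law $\nu$. Since $\sigma$ is a stopping time for the coins and the path, and $B_R\subset B_L$,
$$h(0)=E_0\big(\lambda^\sigma h(X_\sigma)\big).$$
Take the conditional expectation given $\eta^0$. On the right, replace $\lambda^\sigma$ by $1$, replace $h(X_\sigma)$ by $\Psi_{X_\sigma}(\eta^{X_\sigma})$, and replace the latter by $\Psi_0(\eta^{X_\sigma})$. With $m=\int\Psi_0\,d\nu$, we obtain from (\ref{shift}) and (\ref{fail}) that
$$\abs{\Psi_0(\eta^0)-m}\leq\EE\Big((1-\lambda)E_0T_{B_R}+\max_{\abs{y}\leq R}\abs{h(y)-\Psi_y(\eta^y)}\;\Big|\;\eta^0\Big)+CL^{-1/2}.$$
By Proposition \ref{local}, the maximum has $L^q$ norm at most $CL^{d/q-4\gamma}\leq CL^{-2\gamma}$. This gives the stated bound for $\norm{h(0)-m}_q$, and hence for $\norm{h(0)-\EE h(0)}_q$.
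\end{proof}

By isotropy, the displacement of the $L$-step satisfies $\mathbf E_0Y=0$ and $\mathbf E_0YY^t=v_LI$, with $L^2/d\leq v_L\leq4L^2$. Say that $x$ is \emph{$L$-regular} if the $L$-step from $x$ satisfies (\ref{accuracy}) with $s=L$, $v=v_L$ and $\beta=L^{-\gamma}$. Apply Proposition \ref{concentration} with $\lambda=1$, taking for $F$ the functions $z_i/2L$ truncated to $[-1,1]$ and their pairwise products. Under its hypothesis,
\begin{equation}\label{regular}\PP(x\textrm{ is not }L\textrm{-regular})\leq CL^{-\gamma q}.\end{equation}

\begin{prop}\label{tohom}
Assume (\ref{steady}). For every $N\geq1$ there exist $M=M(\alpha,N,d)$ and $R_0$ such that, if $R\geq R_0$ and points are $(\alpha,M)$-polar at all scales in $[R^{\gamma/d},R^{1-\gamma/4}]$, then
$$\PP\big(\cE(R)>R^{-\gamma/4}\big)\leq R^{-N}.$$
\end{prop}

\begin{proof}
Let $L=[R^{1/(1+\gamma/2)}]$. For large $R$, the interval $[L^{2\gamma/d},4L]$ lies in the given range. If $q$ is large in terms of $\alpha$, $N$ and $d$, then by (\ref{regular}) all points of $B_R$ are $L$-regular with probability at least $1-R^{-N}$. On that event, Proposition \ref{harmonic} with $D=B_R$ gives $\cE(R)\leq CL^{-\gamma/2}\leq R^{-\gamma/4}$.
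\end{proof}

We define $M_0(\alpha)$ to be the constant $M(\alpha,1,d)$ of Proposition \ref{tohom}.

\section{The Proof of the Finite-Volume Criterion}

We now derive (\ref{polar}) from the box-crossing estimate. Fix $K\geq2$ and $c_*\in(0,1)$, and write $\cB(r)=\cB_{K,c_*}(r)$. The first proposition bounds the cost of crossing an annulus in which this estimate may fail.

\begin{prop}\label{cost}
Assume (\ref{steady}). There exist $m_0\geq K$ and $C_1$, depending on $d,K,c_*$, and for each $A\geq1$ there exists $p=p(d,K,c_*,A)>0$, with the following property. Let $R$ be a multiple of $K$, let $m\geq m_0$, and suppose that $s=[R/m]$ satisfies $s>\ell$ and $\PP(\cB(s))\geq1-p$. Then, with probability at least $1-e^{-Am}$,
$$P_x\big(T_{B_{KR}}<H_{B_{R/K+1}}\big)\geq e^{-C_1m}\quad\textrm{for all }\abs{x}=R.$$
\end{prop}

\begin{proof}
Call a node $z\in\Z^d$ good if $\theta_{sz}\omega\in\cB(s)$, and bad otherwise. The node of a site $x$ is $[x/s]$, taken coordinatewise. Nodes at distance one in the supremum norm are called $*$-adjacent. By (\ref{factor}), any $n$ given nodes are all bad with probability at most $p^{cn}$, where $c=c(d,K)$.

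Let $\Lambda=\{\abs{z}\leq4Km\}$. Consider the event that every $*$-connected set $S$ which meets $\Lambda$ and has $\abs{S}\geq m$ contains fewer than $\abs{S}/10$ bad nodes. At most $C^n$ $*$-connected sets of size $n$ contain a given node. The event therefore fails with probability at most $\abs{\Lambda}\sum_{n\geq m}(2C)^np^{cn/10}$, which is at most $e^{-Am}$ for small $p$. We work on this event. In particular, each $*$-component $\cC$ of bad nodes which meets $\Lambda$ has fewer than $m/10$ elements.

For such a component, let the \emph{obstacle} $\overline\cC$ be the complement of the infinite nearest-neighbor component of $\Z^d\setminus\cC$. Let $\partial\cC$ be the set of nodes outside $\overline\cC$ which are $*$-adjacent to $\cC$. These nodes are good, and $\partial\cC$ is $*$-connected, as is true for the exterior boundary of any finite $*$-connected set \cite[Lemma 2.23]{Ke}. Call a node \emph{free} if it belongs to no obstacle. Free nodes in $\Lambda$ are good.

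If $\overline\cC$ is maximal under inclusion, then $\partial\cC$ consists of free nodes. Indeed, the nodes within distance one of $\cC$ form a connected set disjoint from any other component $\cC'$. If this set met $\overline{\cC'}$, it would lie in a finite component of $\Z^d\setminus\cC'$, and $\overline{\cC'}$ would strictly contain $\overline\cC$.

Start the walk at $x$, and choose $e$ with $x\cdot e=R$. The walk almost surely leaves any finite set. It therefore reaches a site with a free node $z_1$ while its node stays within distance $m/10+1$ of the initial one. Consider the line $\{z_1+te:0\leq t\leq2Km\}\subset\Lambda$. Let $\mathcal W$ consist of the free nodes of this line together with the sets $\partial\cC$, for all maximal obstacles $\overline\cC$ which the line meets. Then $\mathcal W$ consists of good nodes, and it contains a $*$-path from $z_1$ to a node within distance $m/10+1$ of the end of the line.

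The line meets each of these components $\cC$, so its union with them is a $*$-connected set $S$. Fewer than a tenth of the nodes of $S$ are bad, so $\abs{S}\leq3Km$ and $\abs{\mathcal W}\leq3^{d+1}Km$. By (\ref{cross1}), with probability at least $c_*^{\abs{\mathcal W}}$ the walk visits in turn the boxes $B_s(sz)$ along this path, while staying within distance $Ks$ of their centers. For large $m_0$, it then remains in $\{y\cdot e>R/2\}$, and the last box lies outside $B_{KR}$.
\end{proof}

\begin{prop}\label{topolar}
Assume (\ref{steady}) and let $\alpha=\log2/(3\log K)$. For every $M\geq1$ there exist $p=p(d,K,c_*,M)>0$ and $r_0$ such that, if $r\geq r_0$ and $\PP(\cB(s))\geq1-p$ for all $s\in[r^{1/3},r]$, then points are $(\alpha,M)$-polar at scale $r$.
\end{prop}

\begin{proof}
Let $S_j=\{\abs{z}=K^j\}$ and
$$\xi_j=\max_{x\in S_j}\frac{P_x(H_{S_{j-1}}<H_{S_{j+1}})}{P_x(H_{S_{j+1}}<H_{S_{j-1}})}.$$
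Let $j_0$ be the least integer with $K^{j_0}\geq r^{1/2}$, let $i$ be the greatest with $K^i\leq r$, and set $n=i-j_0$. The function
$$f(j)=\sum_{k=j}^{i+1}\;\prod_{l=j_0+1}^k\xi_l,\qquad j_0\leq j\leq i+2,$$
is a supermartingale along the successive visits of the walk to distinct spheres $S_j$, until $S_{j_0}$ or $S_{i+2}$ is reached. Since $f(j_0)\geq1$ and $2r\leq K^{i+2}$,
\begin{equation}\label{chain}\max_{\abs{x}=r}P_x(H_0<T_{B_{2r}})\leq f(i)=(1+\xi_{i+1})\prod_{j=j_0+1}^i\xi_j.\end{equation}

For $j_0<j\leq i+1$, set $m_j=0$ if $\xi_j\leq1/4$. Otherwise let $m_j$ be the least integer $m\geq m_0$ with $\xi_j\leq e^{C_1m}$. With $C_2=C_1+2$ we have $\xi_j\leq\frac14e^{C_2m_j}$. Given $A$, for small $p$ and large $r$, (\ref{cross2}) and Proposition \ref{cost} give
$$\PP(m_j>0)\leq p\quad\textrm{and}\quad\PP(m_j>m)\leq e^{-Am}\quad\textrm{for }m_0\leq m\leq\log r.$$
For large $A$, and $p$ small in terms of $A$, the variables $\tilde m_j=m_j\wedge[\log r]$ thus satisfy $\EE e^{A\tilde m_j/2}\leq3$.

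The variables $\tilde m_j$ with $j$ in a fixed residue class modulo three are independent. By H\"older's and Chebyshev's inequalities,
$$\PP\Big(\sum_jm_j>\frac{n\log2}{C_2}\Big)\leq(n+1)e^{-A[\log r]}+3^{n+1}\exp\Big(-\frac{An\log2}{6C_2}\Big).$$
Since $\abs{n-\log r/(2\log K)}\leq2$, this is at most $r^{-M}$ if $A$ is large in terms of $d,K,c_*$ and $M$. Outside this event, the right side of (\ref{chain}) is at most $2^{1-n}\leq r^{-\alpha}$.
\end{proof}

From now on $\alpha_1$ is the exponent of Proposition \ref{topolar} for $K=K_1$, and $\gamma$ is defined by (\ref{exponents}) with $\alpha=\alpha_1$. Both depend only on $d$.

\begin{prop}\label{induction}
Assume (\ref{steady}). There exist $\epsilon_0,\vartheta_0$ depending only on $d$, and $L_0=L_0(d,\kappa,\ell)$, such that (\ref{window}) for one $L\geq L_0$ implies that $\cE(R)\to0$ in probability.
\end{prop}

\begin{proof}
Let $M=M_0(\alpha_1)$, and let $p$ be given by Proposition \ref{topolar} for $K_1$, $c_1$ and $M$. Set $\epsilon_0=\epsilon_1\wedge(p/2)$ and $\vartheta_0=\gamma/3d$. Let $R>L$, and suppose inductively that the inequality in (\ref{window}) holds at all scales in $[L^{\vartheta_0},R-1]$.

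If $r\in[R^{\gamma/d},R^{1-\gamma/4}]$ and $s\in[r^{1/3},r]$, then $2K_1s$ and $2K_1^2s$ belong to this range, provided $L_0$ is large. By Proposition \ref{tocross}, $\PP(\cB_{K_1,c_1}(s))\geq1-p$. By Proposition \ref{topolar}, points are $(\alpha_1,M)$-polar at every such scale $r$. Proposition \ref{tohom} now gives
$$\PP\big(\cE(R)>R^{-\gamma/4}\big)\leq R^{-1}.$$
For large $L_0$ this implies the inequality in (\ref{window}) at scale $R$. The last display therefore holds for all $R>L$.
\end{proof}

\section{The Green Function and the Invariant Measure}

Suppose that
\begin{equation}\label{hom}\cE(R)\to0\quad\textrm{in probability.}\end{equation}
By Propositions \ref{tocross} and \ref{topolar}, for every $M$, points are $(\alpha_1,M)$-polar at all large scales. Hence Proposition \ref{concentration} holds for every $q$. By (\ref{regular}) and Proposition \ref{tohom}, for every $N$,
\begin{equation}\label{tails}\PP(0\textrm{ is not }L\textrm{-regular})+\PP\big(\cE(L)>L^{-\gamma/4}\big)\leq C_NL^{-N}.\end{equation}

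We first exclude deep traps, by finding a ray along which the walk can be steered in either direction.

\begin{prop}\label{ray}
Assume (\ref{steady}) and (\ref{hom}). There is $C>0$ such that, for every $q$ and every large integer $u$, with probability at least $1-C_qe^{-qu}$,
$$P_0\big(T_{B_{2^u}}<H_0^+\big)\geq e^{-Cu}\quad\textrm{and}\quad\min_{x\in B_{2^u}}P_x\big(H_0<T_{B_{C2^u}}\big)\geq e^{-Cu}.$$
\end{prop}

\begin{proof}
Let $j_0=[\log_2u]$. For a large constant $C_3=C_3(d)$ and $j_0\leq j\leq2u$, set
$$k_j=C_3(u/j)^{1/2}\quad\textrm{and}\quad s_j=[2^j/k_j].$$
For large $u$ we have $s_j\geq2^{j/2}$ and $s_j\leq s_{j+1}\leq3s_j$. The nodes of level $j$ are the points $z\in s_j\Z^d$ with $2^{j-1}\leq\abs{z}_2\leq2^{j+2}$. There are at most $C2^{jd/2}$ of them.

Call such a node open if $\cE(80ds_j,\theta_z\omega)\leq\epsilon$, where $\epsilon$ is given by Proposition \ref{tocross} for $a=1/80d$, and closed otherwise. If $z$ is open and $x,y\in B_{10s_j}(z)$, the walk from $x$ reaches $B_{s_j}(y)$ before leaving $B_{80ds_j}(z)$ with probability at least $c$. For large $C_3$, the $\ell$-neighborhood of the latter box lies in $\{2^{j-2}\leq\abs{\cdot}_2\leq2^{j+3}\}$. The nodes can therefore be divided into a bounded number $\chi$ of classes, within each of which their states are independent.

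Let $Z$ be the sum of the levels of the closed nodes. For each $t>0$, H\"older's inequality and (\ref{tails}), with $N$ large, give
\begin{equation}\label{closed}\EE e^{tZ}\leq\exp\Big(\sum_jC_N2^{jd/2}e^{\chi tj}2^{-jN/2}\Big)\leq C_t.\end{equation}

Let $t_0=2^{j_0}$, $j(i)=[\log_2t_i]$ and $t_{i+1}=t_i+s_{j(i)}$, and stop at the first $n$ with $t_n\geq2^{u+1}\sqrt d$. Then $n\leq C\sum_jk_j\leq Cu$. For a Euclidean unit vector $v$, let $y_i$ be a lattice point nearest to $t_iv$, and let $z_i$ be a node of level $j(i)$ nearest to $y_i$. If $v$ is uniformly distributed, a given node of level $j$ is among the $z_i$ with probability at most
$$Ck_j^{1-d}\leq Ck_j^{-2}\leq Cj/u.$$
So, if $Z<cu$, there is a direction $v$ for which every $z_i$ is open. By (\ref{closed}), $\PP(Z\geq cu)\leq C_qe^{-qu}$ for every $q$.

For such a direction let $Q_i=B_{s_{j(i)}}(y_i)$. The walk passes from $Q_i$ to $Q_{i+1}$, or from $Q_{i+1}$ to $Q_i$, with probability at least $c$, without visiting the origin or leaving $B_{C2^u}$. By (\ref{elliptic}), it passes between the origin and any point of $Q_0$ along a shortest path with probability at least $\kappa^{Cu}$. Since $Q_n$ lies outside $B_{2^u}$, the first claim follows.

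The radius of $Q_n$ is at least $c2^u$. By (\ref{steer}) at a scale $C2^u$ and by (\ref{tails}), outside an event of probability $C_qe^{-qu}$ the walk reaches $Q_n$ from any point of $B_{2^u}$, before leaving $B_{C2^u}$, with probability at least $c$. This gives the second claim.
\end{proof}

\begin{prop}\label{green}
Assume (\ref{steady}) and (\ref{hom}). There exist $C_4>0$ and a random variable $\cK\geq1$ with finite moments of all orders such that, for all $x$,
$$G(x,0)\leq\cK(1+\abs{x})^{2-d}\quad\textrm{and}\quad G_{B_{C_4\abs{x}+\cK}}(x,0)\geq\cK^{-1}(1+\abs{x})^{2-d}.$$
\end{prop}

\begin{proof}
Let $L(x)=[\abs{x}_2^{1-\gamma/4}]$. Let $u$ be the least integer above a large constant such that the conclusions of Proposition \ref{ray} hold and, with $R=2^{u-2}$, every $x$ with $\abs{x}_2\geq R$ is $L(x)$-regular. By Proposition \ref{ray} and (\ref{tails}), $u$ has exponential moments of all orders.

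Consider the chain which performs the $L(x)$-step from its current position $x$, and the functions
$$\psi^\pm(x)=\abs{x}_2^{2-d}\big(1\mp\abs{x}_2^{-\gamma/8}\big).$$
For $\abs{x}_2\geq R$ we have $\mp v_{L(x)}\Delta\psi^\pm(x)\geq cL(x)^2\abs{x}_2^{-d-\gamma/8}$. The right side of (\ref{taylor}) is at most
$$CL(x)^{1-\gamma}\abs{x}_2^{1-d}+CL(x)^3\abs{x}_2^{-1-d},$$
which is smaller by a power of $\abs{x}_2$. Thus, until the chain enters $\{\abs{\cdot}_2<R\}$, $\psi^+$ is a supermartingale and $\psi^-$ is a submartingale. During a step from $x$ with $\abs{x}_2\geq R$, the walk stays within Euclidean distance $\abs{x}_2/2$ of $x$. In particular it cannot visit the origin before the chain enters this ball.

Optional stopping for $\psi^+$ gives
$$P_x(H_0<\infty)\leq2(R/\abs{x}_2)^{d-2}\quad\textrm{for }\abs{x}_2\geq R.$$
This is at most $1/2$ outside $B_{2^u}$, so $G(0,0)\leq2e^{Cu}$ by Proposition \ref{ray}. Since $G(x,0)=P_x(H_0<\infty)G(0,0)$, the upper bound follows with $\cK=e^{C'u}$ for large $C'$.

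Optional stopping for $\psi^-$ shows that the chain started at $x$, with $\abs{x}_2\geq R$, enters $\{\abs{\cdot}_2<R\}$ before $\{\abs{\cdot}_2\geq8\abs{x}_2\}$ with probability at least $c(R/\abs{x}_2)^{d-2}$. From any point of $\{\abs{\cdot}_2<R\}$, the walk hits the origin before leaving $B_{C2^u}$ with probability at least $e^{-Cu}$. This gives the lower bound.
\end{proof}

\begin{prop}\label{measure}
Assume (\ref{steady}) and (\ref{hom}). Then $cL^2\leq\mathbf E_0T_{B_L}\leq CL^2$ for large $L$. There is an invariant probability measure $\pi=\rho\,\PP$ with $c\cK^{-1}\leq\rho\leq C\cK$. It is ergodic, and it is the only absolutely continuous invariant probability measure.
\end{prop}

\begin{proof}
Let $\Gamma_L=\sum_yG_{B_L(y)}(y,0)$. By Proposition \ref{green},
$$c\cK^{-1}L^2\,\mathbf 1_{\{L\geq C\cK\}}\leq\Gamma_L\leq C\cK L^2.$$
By stationarity, for every bounded measurable $f$,
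$$\EE(f\Gamma_L)=\mathbf E_0\sum_{n<T_{B_L}}f(\theta_{X_n}\omega).$$
The case $f=1$ proves the first claim.

Let $\rho_L=\Gamma_L/\EE\Gamma_L$ and $\Pi f(\omega)=\sum_e\omega_0(e)f(\theta_e\omega)$. The Markov property gives
$$\abs{\EE(\rho_L(\Pi f-f))}\leq2\sup\abs{f}/\EE\Gamma_L\to0.$$
The $\rho_L$ are bounded in $L^2(\PP)$. Any weak limit point $\rho$ is an invariant probability density satisfying the stated bounds.

The last assertion is Kozlov's theorem \cite[Theorem 1.2]{BS}. It states that, for an ergodic and elliptic $\PP$, an absolutely continuous invariant probability measure is equivalent to $\PP$, ergodic and unique.
\end{proof}

The final proposition of this section is a converse, and does not assume (\ref{hom}).

\begin{prop}\label{converse}
Assume (\ref{steady}). There is $p_0=p_0(d)$ such that condition (d) of Theorem \ref{main} implies condition (b), with $\alpha=(d-2)/2d$.
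\end{prop}

\begin{proof}
Write $\rho(x)=\rho(\theta_x\omega)$ and $\cL f(x)=\sum_e\omega_x(e)(f(x+e)-f(x))$. Invariance means that, almost surely, $\sum_x\rho(x)\cL f(x)=0$ for every finitely supported $f$.

Let $u(x)=P_x(H_0<T_{B_{2r}})$, fix $\abs{y}=r$, and set $s=u(y)$. The function $\phi(t)=(s-t)_+^2$ satisfies
$$\phi(t')-\phi(t)-\phi'(t)(t'-t)\geq(t'\wedge s-t\wedge s)^2.$$
Apply invariance to $\phi(u)-s^2$ and to $u$. Since $\cL u=0$ on $B_{2r}\setminus\{0\}$ and $\phi'(u(0))=0$, the function $u_s=u\wedge s$ satisfies
$$\sum_{x,e}\rho(x)\omega_x(e)\big(u_s(x+e)-u_s(x)\big)^2\leq2s\sum_{x\notin B_{2r}}\rho(x)\cL u(x)=-2s\rho(0)\cL u(0)\leq2s\rho(0).$$
By the maximum principle, there is a path from $y$ to the origin along which $u\geq s$. Thus $u_s=s$ at no fewer than $r$ sites. The Sobolev inequality on $\Z^d$ now gives
$$s^2r^{(d-2)/d}\leq\norm{u_s}^2_{\ell^{2d/(d-2)}}\leq C\sum_{x,e}\big(u_s(x+e)-u_s(x)\big)^2\leq\frac{Cs\rho(0)}{\min_{B_{2r}}\rho}.$$
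So $s\leq Cr^{-2\alpha}\rho(0)/\min_{B_{2r}}\rho$. The ratio $\rho(0)/\min_{B_{2r}}\rho$ exceeds $r^{\alpha/2}$ with probability at most $Cr^{d-\alpha p_0/4}$. It remains to choose $p_0>4(d+M_0(\alpha))/\alpha$.
\end{proof}

\section{The Proof of the Invariance Principle}

It remains to control time. Let $\tau$ be the duration of the $L$-step, and set $m_L=\mathbf E_0\tau$. Under (\ref{hom}), Proposition \ref{measure} gives $cL^2\leq m_L\leq CL^2$. Let $a=\gamma/8$. Say that $x$ is \emph{$L$-controlled} if it is $L$-regular and
$$\abs{E_x\tau-m_L}\leq L^{2-\gamma/2}\quad\textrm{and}\quad E_x\tau^2\leq L^{4+a/2}.$$

\begin{prop}\label{time}
Assume (\ref{steady}) and (\ref{hom}). For every $N$, a given point is $L$-controlled with probability at least $1-C_NL^{-N}$.
\end{prop}

\begin{proof}
By Proposition \ref{green},
$$t_L:=\max_xE_xT_{B_{2L}}\leq CL^2\max_{z\in B_{2L}}\cK(\theta_z\omega).$$
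Hence $\norm{t_L}_q\leq C_qL^{2+a/8}$ for every $q$. The Markov property gives $E_0\tau^2\leq2t_L^2$, so that $\norm{E_0\tau^2}_q\leq C_qL^{4+a/4}$.

Apply Proposition \ref{concentration} with $F=1$ and $\lambda=1-L^{-2-\gamma}$. We obtain $\norm{E_0\lambda^\tau-\mathbf E_0\lambda^\tau}_q\leq C_qL^{-2\gamma}$. Since $0\leq(1-\lambda)\tau-(1-\lambda^\tau)\leq(1-\lambda)^2\tau^2$,
$$\norm{E_0\tau-m_L}_q\leq C_q\big(L^{2-\gamma}+L^{2-\gamma+a/4}\big).$$
The claim follows from Chebyshev's inequality and (\ref{tails}).
\end{proof}

\begin{prop}\label{variance}
Assume (\ref{steady}) and (\ref{hom}). The limit $\overline\sigma^2=\lim_{L\to\infty}v_L/m_L$ exists in $(0,\infty)$.
\end{prop}

\begin{proof}
The ratio is bounded above and below. Let $L^{1+a/2}\leq R\leq L^{1+a}$, and let $U$ be the random box defining the $R$-step. Suppose that all points of $B_{2R}$ are $L$-controlled. Concatenate $L$-steps from the origin, with durations $\tau_k$, and let the $N$th be the first during which the walk leaves $U$. As in (\ref{number}), $E_0N\leq CR^2/L^2$. Optional stopping gives
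\begin{align*}
E_0\abs{X_{T_U}}_2^2&=dv_LE_0N+O\big(RL^{1-\gamma}E_0N+RL\big),\\
E_0T_U&=m_LE_0N+O\big(L^{2-\gamma/2}E_0N+E_0\tau_N\big).
\end{align*}
Here $E_0\tau_N\leq(E_0\sum_{k\leq N}\tau_k^2)^{1/2}\leq CRL^{1+a/4}$. All of the errors are therefore $O(R^2L^{-a/4})$.

Eliminate $E_0N$ and average over $U$ and $\omega$. The excluded environments contribute a negligible amount, by Proposition \ref{time} and the moment bound on $t_R$. We obtain
$$\abs{m_R/v_R-m_L/v_L}\leq CL^{-a/4}.$$
Taking $L=[R^{1/(1+a/2)}]$ shows that the oscillation of the ratio on $[R,R^{1+a/4}]$ is at most $CR^{-a/8}$. Summing over consecutive intervals of this form proves that the sequence is Cauchy.
\end{proof}

\begin{prop}\label{clt}
Assume (\ref{steady}) and (\ref{hom}). Then condition (e) of Theorem \ref{main} holds.
\end{prop}

\begin{proof}
By Proposition \ref{time} and the Borel--Cantelli lemma, almost surely all points of $B_{L^3}$ are $L$-controlled for every large $L$. Fix such an environment and a time horizon. Let $L=[n^{1/(2+2a)}]$, start the walk at $x_n$, and let $\sigma_k$ be the end of its $k$th $L$-step. We need $k=O(n/m_L)=O(L^{2a})$ steps, and they all take place in $B_{L^3}$.

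The sum of the conditional means of the displacements is $O(L^{1+2a-\gamma})=o(\sqrt n)$. After subtracting these means we have a martingale with increments $O(L)=o(\sqrt n)$ and predictable covariance $kv_LI+o(n)$. By Proposition \ref{variance} and the functional central limit theorem for martingales \cite[Theorem 7.1.4]{EK},
$$n^{-1/2}\big(X_{\sigma_{[nt/m_L]}}-x_n\big)$$
converges in law to a Brownian motion with covariance $\overline\sigma^2I$.

Similarly, $\sigma_k-km_L$ is the sum of a term $O(L^{2+2a-\gamma/2})=o(n)$ and a martingale of variance $O(L^{4+5a/2})=o(n^2)$. By Doob's inequality, $\sigma_{[nt/m_L]}/n\to t$ locally uniformly in probability. During each step the walk moves by at most $2L=o(\sqrt n)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{topolar} shows that (a) implies (b), Proposition \ref{tohom} that (b) implies (c), and Proposition \ref{tocross} that (c) implies (a). Propositions \ref{measure} and \ref{clt} show that (c) implies (d) and (e). Proposition \ref{converse} shows that (d) implies (b).

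Suppose that (e) holds. Fix a typical $\omega$, take $n=R^2$, and let $x_R\in B_R$ be such that $x_R/R$ converges along a subsequence. The exit point from the unit cube is an almost surely continuous functional of a Brownian path started anywhere in the closed cube. Since each $p$ in (\ref{error}) is harmonic, $E_{x_R}p(X_{T_{B_R}}/R)-p(x_R/R)\to0$ along this subsequence. Hence $\cE(R)\to0$ almost surely, which gives (c).

The statements about $\pi$, $\rho$ and $G$ are Propositions \ref{green} and \ref{measure}, after multiplying $\cK$ by a constant. The bound on $\cE(R)$ is (\ref{tails}), with $\gamma_0=\gamma/4$. The bound on the exit time follows from Proposition \ref{time}, because $T_{B_R}$ is at most the duration of the $R$-step.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion} and Corollary \ref{stable}]
Condition (c) implies (\ref{window}) for all large $L$, and Proposition \ref{induction} is the converse. If $\PP$ is diffusive, choose $L\geq L_0$ such that $\PP(\cE(R)\geq\epsilon_0)<\epsilon_0$ for all $R\in[L^{\vartheta_0},L]$. Each $\cE(R)$ is a continuous function of finitely many coordinates of $\omega$. These finitely many strict inequalities therefore persist in a neighborhood of $\PP$, and every law in that neighborhood is diffusive. The neighborhood contains all the laws $\PP'$ of Corollary \ref{stable} when $\delta$ is small.

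Finally, a doubly stochastic environment satisfies (d) with $\rho=1$. A conductance model satisfies (d) with $\rho$ proportional to the conditional expectation, given $\omega$, of the total conductance at the origin.
\end{proof}

\end{document}
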